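\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathscr A}
\newcommand{\W}{\mathcal W}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\kk}{\mathbf k}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}

\title{Realization of DG-categories by Legendrian and Lagrangian invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which DG-categories over $\Q$ are partially wrapped Fukaya categories of Weinstein pairs. Up to Morita equivalence they are exactly the finite cell categories. The ambient manifold can always be taken to be $\C^N$, with a stop obtained from the affine Fermat cubic by omitting critical handles.

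We also show that every directed $A_\infty$-category over $\Q$ is the Fukaya--Seidel category of an exact Lefschetz fibration. The fiber is obtained by surgery on a link of Legendrian unknots. Applying the Koszul duality of Ekholm and Lekili to this link, we realize all sufficiently high Calabi--Yau completions of any finite cell category as wrapped Fukaya categories of Weinstein manifolds.

As applications, we characterize the smooth projective varieties over $\Q$ that are mirror to a Weinstein pair, and we construct a Weinstein manifold whose symplectic cohomology vanishes modulo every prime but not over $\Q$.
\end{abstract}
\maketitle

\section{Introduction}
We begin with a realization question from topology, and then state its symplectic analogue together with our answer. Sections \ref{i:lef} and \ref{i:cy} treat the same question for Lefschetz fibrations and for Weinstein manifolds. Section \ref{i:app} describes applications and earlier work, and Section \ref{i:ex} goes through a small example.

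Let $M$ be a finite simply-connected complex. By the theorem of Adams \cite{Ad}, the chains on the based loop space of $M$ are the cobar construction of the chains on $M$. This infinite-dimensional algebra is therefore governed by finitely many cells. Few algebras arise in this way, since the cup product on $M$ is homotopy commutative.

Ekholm and Lekili \cite{EL} found a symplectic version of this picture. The complex $M$ is replaced by a union $L$ of Lagrangians with Legendrian boundary $\Lambda$, its cochains by the Floer algebra $CF^*(L)$, and the chains on its loop space by the Chekanov--Eliashberg algebra $CE^*(\Lambda)$. Under a connectivity assumption,
\[
CE^*(\Lambda)\simeq\Omega CF_*(L).
\]
They use this to compute the invariants of given Legendrians. We use it in the other direction. Since the wrapped category is governed by finitely many cells of a skeleton, we try to prescribe it by building the skeleton out of suitable finite complexes. With many components the constraint from commutativity disappears, and rationally nothing replaces it.

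A DG-category is \emph{finite cell} if it has finitely many objects and is free on finitely many homogeneous morphisms $x_1,\dots,x_s$, where $dx_i$ is a polynomial in $x_1,\dots,x_{i-1}$. Constant terms are allowed. A \emph{Weinstein pair} $(X,F)$ consists of a Weinstein manifold $X$ of finite type and a Weinstein hypersurface $F$ in its ideal boundary. We assume that grading and orientation data are given, so that the partially wrapped Fukaya category $\W(X,F)$ of \cite{GPS2} is $\Z$-graded. Coefficients are rational unless otherwise indicated. We write $\Perf$ for perfect modules, and quotient categories are idempotent completed.

Kontsevich \cite{Ko} proposed Lagrangian skeleta as a source of DG-categories of finite type. Our first result says which categories this source produces.

\begin{thm}\label{t:pairs}
For a DG-category $\A$ over $\Q$ the following are equivalent.
\begin{enumerate}
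\item $\A$ is Morita equivalent to a finite cell category.
\item $\Perf\A\simeq\Perf\W(X,F)$ for some Weinstein pair $(X,F)$.
\item $\Perf\A\simeq\Perf\W(\C^N,F)$ for some $N$, where $F$ is obtained from the Fermat cubic $\{z_1^3+\dots+z_N^3=1\}$ by omitting some of its $3^N$ critical handles.
\end{enumerate}
\end{thm}

The new implication is $(1)\Rightarrow(3)$. It is proved as Theorem \ref{t:fermat}, in a form valid over any ring for categories that lift to the sphere spectrum. The implication $(2)\Rightarrow(1)$ is a combination of known results, see Section \ref{s:converse}.

\subsection{Lefschetz fibrations}\label{i:lef}
An $A_\infty$-category with objects $1,\dots,r$ is \emph{directed} if $\Hom(i,i)=\Q$, $\Hom(i,j)=0$ for $i>j$, and $\Hom(i,j)$ has finite-dimensional cohomology for $i<j$. The Fukaya--Seidel category of a Lefschetz fibration is the directed category of a distinguished basis of graded vanishing cycles \cite{Se}.

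\begin{thm}\label{t:lef}
Every directed $A_\infty$-category over $\Q$ is quasi-isomorphic to the Fukaya--Seidel category of an exact Lefschetz fibration. For any sufficiently large $n$, the fiber can be obtained from the $2n$-ball by attaching handles along a link of standard Legendrian unknots.
\end{thm}

We prove this in Section \ref{s:lag}.

\subsection{Duality and Weinstein manifolds}\label{i:cy}
The wrapped Fukaya category of a Weinstein $2n$-manifold without a stop is $n$-Calabi--Yau \cite{Ga}, so Theorem \ref{t:pairs} cannot hold with $F$ empty. For a smooth category $\A$ with inverse dualizing bimodule $\A^!$, let $\Pi_n(\A)=T_\A(\A^![n-1])$ be Keller's Calabi--Yau completion \cite{Ke}.

\begin{thm}\label{t:cy}
Let $\A$ be a finite cell category over $\Q$. For every sufficiently large $n$ there is a Weinstein $2n$-manifold $X$ with $\Perf\W(X)\simeq\Perf\Pi_n(\A)$.
\end{thm}

The proof, in Section \ref{s:dual}, applies the duality of \cite{EL} to the link of Theorem \ref{t:lef}.

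\subsection{Applications and earlier work}\label{i:app}
In Section \ref{s:app} we show that a smooth projective variety $Y$ over $\Q$ is homologically mirror to a Weinstein pair exactly when the class of its diagonal comes from $K_0(Y)\otimes K_0(Y)$. We find a Weinstein pair whose category is a phantom. We also prove the following.

\begin{thm}\label{t:primes}
There is a Weinstein manifold $X$ of finite type with $SH^*(X;\Q)\ne0$ and $SH^*(X;\mathbb F_p)=0$ for every prime $p$.
\end{thm}

The constructions of Abouzaid--Seidel \cite{AS2} and Lazarev--Sylvan \cite{LS} give vanishing at a prescribed finite set of primes.

The realization results known to us concern particular families. On the partially wrapped side these include gentle algebras \cite{HKK,LP}, toric varieties \cite{Ku,GPS3} and homotopy path algebras \cite{FH}. Calabi--Yau completions have been obtained from plumbings \cite{EtL,KL} and from certain Milnor fibers \cite{LU,Li}.

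Several of our ingredients have precedents. Localizing by removing a handle, and encoding a chain complex in a Lagrangian disk by means of a finite complex, are ideas from \cite{AS2,LS}. Theorem \ref{t:cube} is a derived relative of the theorem of Neeman, Ranicki and Schofield \cite{NRS} that finitely presented algebras are, up to Morita equivalence, localizations of finite-dimensional ones. The use of star-shaped domains is modeled on toric mirror symmetry \cite{FLTZ}. That stabilization turns a Floer algebra into a trivial extension is due to Seidel \cite{Se2}, and this was combined with Koszul duality in \cite{Li,LU}.

\begin{rem}
We do not control the dimensions of our manifolds. In particular, the mirror of a variety is typically of much larger dimension than the variety. Theorem \ref{t:cy} is not a classification of the wrapped Fukaya categories of Weinstein manifolds. Over $\Z$ we obtain only a sufficient condition for realizability; compare the example of Ward \cite{Wa}, which has no lift to the sphere spectrum.
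\end{rem}

\subsection{An example -- the cubic surface}\label{i:ex}
Let $N=3$. With the whole cubic as a stop, a module over the Fukaya category is a commutative cube of chain complexes. The $27$ critical handles correspond to the $27$ faces of the cube, of all dimensions. Omitting a handle imposes the condition that the total complex of its face is acyclic.

Omit the handles of the initial and the final vertex. These two complexes must then vanish, and what remains is a representation of a hexagon with alternating arrows. Omitting the handle of an edge makes its arrow invertible. If four consecutive edges are omitted we obtain the Kronecker quiver, if five are omitted we obtain $\Q[t]$, and if all six are omitted we obtain $\Q[t^{\pm1}]$. So one surface contains stops that are mirror to $\mathbb P^1$, $\mathbb A^1$ and $\mathbb G_m$.

\section{Algebraic preliminary}
The purpose of this section is to describe the modules over any finite cell category as cubical diagrams in which certain faces are acyclic. Diagrams, limits and morphism complexes are understood in the homotopical sense. All classes of categories that we consider are closed under taking opposites, so we do not keep track of conventions that differ by an opposite.

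\subsection{Finite cell categories}\label{s:cell}
Let $\A$ be finite cell and let $\A_i$ be generated by $x_1,\dots,x_i$. A module consists of a complex $M(a)$ for each object and a twisting cochain, that is, an operator for each generator satisfying the equations given by the differential. The equation for $x_i$ says that it is a null-homotopy of $dx_i$. Since $\A_i$ is a homotopy pushout of $\A_{i-1}$, this description also holds for $\infty$-categories of modules:
\begin{equation}\label{e:cell}
\Mod\A_i\simeq\{M\in\Mod\A_{i-1}\text{ with a null-homotopy of the action of }dx_i\}.
\end{equation}

A \emph{finite cell spectral category} is defined in the same way. One starts from a finite set of objects and attaches finitely many cells along classes in the homotopy groups of the morphism spectra. Its modules take values in the category $\Sp$ of spectra and again satisfy \eqref{e:cell}.

\begin{lem}\label{l:lift}
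Every finite cell category over $\Q$ is equivalent to $\tilde\A\otimes\Q$ for a finite cell spectral category $\tilde\A$.
\end{lem}
\begin{proof}
Suppose $\A_{i-1}\simeq\tilde\A_{i-1}\otimes\Q$. By Serre's finiteness theorem the homology of $\A_{i-1}$ is $\pi_*\tilde\A_{i-1}\otimes\Q$. Hence a nonzero multiple of $[dx_i]$ lifts, and we attach a cell along the lift. Rescaling $x_i$, or changing $dx_i$ by a boundary, does not change $\A_i$ up to isomorphism.
\end{proof}

A directed category is quasi-isomorphic to a finite cell category, namely the cobar construction of the bar construction of its minimal model. The quotient of a finite cell category by a twisted complex is again finite cell up to Morita equivalence, since one can adjoin the matrix entries of a contracting homotopy.

\subsection{Diagrams and labeled complexes}
Let $P$ be a finite poset, and let $P_\bot$ be $P$ with a new least element. For $p\in P$ let $h_p\colon P\to\Sp$ be the diagram that corepresents evaluation at $p$. It is the sphere spectrum on $P_{\ge p}$ and zero elsewhere.

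Write $J(K)$ for the poset of simplices of a simplicial complex $K$. A \emph{$P$-complex} is a finite simplicial complex $K$ with a base vertex and an order-preserving labeling $\ell\colon J(K)\to P_\bot$, which takes the value $\bot$ exactly at the base vertex. The simplices with label $\le p$ form a based subcomplex $K(p)$.

\begin{lem}\label{l:complex}
\begin{enumerate}
\item[(a)] For every diagram $M$ of finite spectra on $P$ there are a $P$-complex $K$ and an integer $d$ with $\Sigma^\infty K(-)\simeq\Sigma^dM$.
\item[(b)] For every diagram $M$ of rational complexes with finite-dimensional cohomology there are $K$ and $d$ with $\tilde C_*(K(-);\Q)\simeq M[d]$.
\item[(c)] If $G\colon P_\bot\to\Sp$ has $G(\bot)=0$, then
\[
\Map(\Sigma^\infty K(-),G|_P)\simeq\lim_{\tau\in J(K)}G(\ell\tau),
\]
naturally in $G$ and for inclusions of $P$-complexes.
\end{enumerate}
\end{lem}
\begin{proof}
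(a) Let $p$ be minimal with $M(p)\neq0$. The cofiber of $h_p\otimes M(p)\to M$ vanishes at $p$ and agrees with $M$ outside $P_{\ge p}$. Repeating this along a linear extension of $P$ shows that $M$ is built by attaching finitely many cells along maps $\Sigma^qh_p\to M'$.

Suppose that $\Sigma^dM'$ is realized by a based CW complex $K'$ with labeled cells, where a cell with label $p$ is attached to $K'(p)$. The next attaching map is a stable homotopy class of $K'(p)$. After suspending $K'$ enough times it is represented by a based map from a sphere, along which we attach a cell with label $p$. This realizes a suspension of $M$ by a labeled CW complex. Now go through its cells in order, replacing each attaching map by a simplicial approximation with values in the subcomplex of labels $\le p$, and each cell by a simplicial mapping cone. All the new simplices are labeled $p$.

(b) The same argument applies, after multiplying each attaching map by a nonzero integer as in Lemma \ref{l:lift}.

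(c) On $P_\bot$ we have $\Sigma_+^\infty K(-)\simeq\operatorname{colim}_{\tau\in J(K)^{op}}h_{\ell\tau}$, because the value of the right side at $p$ is given by the nerve of $J(K(p))^{op}$. The reduced diagram differs from this by $h_\bot$, and $\Map(h_\bot,G)=0$. Since the reduced diagram vanishes at $\bot$, maps out of it can be computed on $P$.
\end{proof}

\subsection{Sketches}
We borrow a term from Ehresmann. A \emph{sketch} is a finite poset $P$ with a finite set $\mathcal C$ of \emph{conditions} $(v,J)$, where $v\in P$ and $J\subset P_{>v}$. A \emph{model} is a diagram $G\colon P\to\Sp$ such that
\[
G(v)\longrightarrow\lim_JG
\]
is an equivalence for every condition. The condition $(v,\varnothing)$ says that $G(v)=0$, and $(v,\{w\})$ says that $G(v)\to G(w)$ is invertible.

Each condition is the vanishing of a functor corepresented by a finite diagram, meaning a diagram of finite spectra. By the localization theorem of Neeman and Thomason \cite{Ne}, the compact objects of the category of models $\Mod(P,\mathcal C)$ form the idempotent completion of the Verdier quotient of finite diagrams by these objects.

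We will enlarge sketches in two ways.

\emph{Gluing on top.} Given an order-preserving map $\phi\colon J\to P$, order $P\sqcup J$ by declaring $p<j$ when $p\le\phi(j)$, and add the conditions $(\phi(j),\{j\})$. The inclusion of $P$ has a right adjoint $\rho$, equal to $\phi$ on $J$. The new conditions say that $G\simeq\rho^*(G|_P)$. So the category of models does not change.

\emph{Adding a minimal element.} Given an upward closed set $U\subset P$, add a minimal element $w$ with $P_{>w}=U$. An extension of $G$ to $w$ is a spectrum $G(w)$ with a map to $\lim_UG$. If we impose $G(w)=0$, the category of models does not change.

\begin{prop}\label{p:sketch}
For every finite cell spectral category $\A$ there is a sketch with $\Mod\A\simeq\Mod(P,\mathcal C)$, such that evaluation at each object of $\A$ corresponds to evaluation at an element of $P$.
\end{prop}
\begin{proof}
For $\A_0$, take the set of objects with the discrete order and no conditions. Suppose that $(P,\mathcal C)$ has been found for $\A_{i-1}$.

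The attaching class of the next cell acts as a natural transformation between shifts of two evaluation functors. By the Yoneda lemma it is a morphism between shifts of two objects $h_p$ in the Verdier quotient. Writing it as a fraction, we see that it is isomorphic to the image of a morphism $g\colon M\to M'$ of finite diagrams. By \eqref{e:cell}, an $\A_i$-module is thus a model $G$ with a null-homotopy of
\[
g^*\colon\Map(M',G)\to\Map(M,G).
\]

Regard $g$ as a diagram on $P\times\{0<1\}$ and apply Lemma \ref{l:complex}(a). Let $K'$ be the resulting complex and let $K\subset K'$ be the subcomplex with labels in $(P\times\{0\})_\bot$. After projecting the labels to $P_\bot$, the inclusion $K\subset K'$ realizes $\Sigma^dg$. Put $J=J(K)$ and $J'=J(K')$, and add $\bot$ to the sketch with the condition $G(\bot)=0$. By Lemma \ref{l:complex}(c), $g^*$ is, up to an overall shift, the restriction map
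\begin{equation}\label{e:res}
\lim_{J'}G\circ\ell\longrightarrow\lim_JG\circ\ell .
\end{equation}

Glue $J'$ on top along $\ell$. Then glue a copy $J^\sharp$ of $J$ on top along the inclusion $J\subset J'$. Next add a minimal element $z$ below $J^\sharp$, with the condition $G(z)=0$. So far the models are unchanged. Finally, add a minimal element $w$ below the upward closed set
\[
U=J'\cup J^\sharp\cup\{z\},
\]
with the condition $(w,J')$.

The set $U$ is the union of the upward closed sets $J'\cup J^\sharp$ and $\{z\}\cup J^\sharp$, which intersect in $J^\sharp$. Every chain of $U$ lies in one of them, so the limit over $U$ is the corresponding pullback. The limit over $J'\cup J^\sharp$ is the limit over $J'$, since the inclusion of $J'$ is a left adjoint. The limit over $\{z\}\cup J^\sharp$ is $G(z)=0$. Therefore $\lim_UG$ is the fiber of \eqref{e:res}.

An extension to $w$ satisfying the new condition is thus a section of the map from this fiber to $\lim_{J'}G$. This is the same as a null-homotopy of \eqref{e:res}.
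\end{proof}

\subsection{Cubes}
Let $[1]^N$ be the poset of subsets of an $N$-element set. Its \emph{faces} are the $3^N$ intervals $t=[\sigma,\tau]$. The total fiber of a diagram $G$ on $t$ is
\[
\fib\Bigl(G(\sigma)\to\lim_{\sigma\subsetneq\eta\subset\tau}G(\eta)\Bigr).
\]
It is corepresented by a finite diagram $E_t$. For $N=1$ these are the three terms of the triangle $h_1\to h_0\to h_0/h_1$. In general they are the external products of such terms.

\begin{thm}\label{t:cube}
For every finite cell spectral category $\A$ there are $N$ and a set $T$ of faces of $[1]^N$ such that, for every commutative ring $k$,
\[
\Perf(\A\otimes k)\simeq\Fun([1]^N,\Perf k)\big/\langle E_t\otimes k:t\in T\rangle .
\]
\end{thm}
\begin{proof}
Take the sketch $(P,\mathcal C)$ of Proposition \ref{p:sketch} and let $[1]^N$ be the poset of subsets of $P$. Let $\mathrm{sd}P\subset[1]^N$ be the poset of nonempty chains.

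Consider $\max\colon\mathrm{sd}P\to P$. The fiber over $p$ has a least element $\{p\}$. It is cofinal in $\{\sigma:\max\sigma\le p\}$, since its inclusion has the left adjoint $\sigma\mapsto\sigma\cup\{p\}$. Hence, if $G$ inverts all arrows in the fibers, its left Kan extension has value $G(\{p\})$ at $p$. It follows that pullback along $\max$ is fully faithful, with image the diagrams that invert these arrows. It is enough to invert the arrows that add one element, and these are edges of the cube.

Diagrams on $\mathrm{sd}P$ are the same as diagrams on $[1]^N$ that vanish on $\varnothing$ and on all subsets that are not chains. Indeed, the first vanishing is a left Kan extension and the second is a right Kan extension. Thus $\Fun(P,\Sp)$ is the category of cubical diagrams with zero total fiber on certain vertices and edges.

Let $(v,J)$ be a condition. The total fiber on $[\{v\},\{v\}\cup J]$ of the cubical diagram associated to $G\colon P\to\Sp$ is
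\[
\fib\Bigl(G(v)\to\lim_{\sigma\in\mathrm{sd}J}G(\max\sigma)\Bigr)\simeq\fib\Bigl(G(v)\to\lim_JG\Bigr).
\]
The equivalence holds because pullback along $\max\colon\mathrm{sd}J\to J$ is fully faithful.

Let $T$ consist of these faces and the vertices and edges above. Then $\Mod\A$ is the right orthogonal of the $E_t$, $t\in T$. Pass to $k$-module objects and then to compact objects.
\end{proof}

\section{Legendrian realization}
We now identify the quotients in Theorem \ref{t:cube} with Fukaya categories, and prove Theorem \ref{t:pairs}.

\subsection{The Fermat cubic}
Give $\C^N$ its radial Liouville form and restrict this form to $V=\{\sum z_i^3=1\}$. The Liouville field of $V$ is a positive multiple of the gradient of $\varphi=|z|^2$. The set
\[
\Sigma=\{z\in V: z_i^3\ge0\text{ for all }i\}
\]
is the join of $N$ three-point sets, which is Pham's model for $V$. It has $3^N$ top-dimensional simplices.

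\begin{lem}\label{l:fermat}
The function $\varphi$ is Morse on $V$. Its critical points are the barycenters of the simplices of $\Sigma$, and their stable manifolds are the open simplices.
\end{lem}
\begin{proof}
The critical point equation is $\bar z_i=cz_i^2$. Multiplying by $z_i$ and summing gives $c=|z|^2>0$. Hence $z_i^3\ge0$ and all nonzero $|z_i|$ are equal. So the critical points are the barycenters. If $j$ coordinates are nonzero, the critical value is $j^{1/3}$.

On a simplex, $\varphi=\sum u_i^{2/3}$ in the affine coordinates $u_i=z_i^3$. The Hessian at the barycenter is therefore negative definite on the tangent space $S$ of the simplex. By plurisubharmonicity it is positive definite on $\sqrt{-1}S$. It is also positive definite in the directions of the vanishing coordinates, which enter the equation of $V$ only to third order and contribute no mixed terms. So the critical point is nondegenerate of index $j-1$.

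The gradient flow commutes with complex conjugation and with multiplication of coordinates by cube roots of unity. It preserves the fixed sets of these symmetries and their products, and hence each open simplex. By the dimension count, the stable manifold of a barycenter lies in its open simplex. Since $\Sigma$ is compact and invariant, the stable manifolds cover it.
\end{proof}

Radial projection embeds a large sublevel set of $\varphi$ as a Weinstein hypersurface in $\partial_\infty\C^N$. All its critical handles lie on the top critical level, so any set $T$ of them can be omitted. Call the resulting Weinstein hypersurface $F_T$. Its core is $\Sigma$ with the corresponding open simplices removed.

\begin{thm}\label{t:fermat}
For every finite cell spectral category $\A$ there are $N$ and $T$ such that
\[
\Perf\W(\C^N,F_T;k)\simeq\Perf(\A\otimes k)
\]
for every commutative ring $k$.
\end{thm}
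\begin{proof}
The category of a pair depends only on the core of the hypersurface \cite[Section 1.1]{GPS2}. For $N=1$ the stop consists of three points. The category is then $\Fun([1],\Perf k)$, and the three linking disks are the three terms of its standard triangle, up to shift.

The cone over $\Sigma$ is the product of $N$ tripods. So $(\C^N,\Sigma)$ is the $N$-th power of this stopped plane, and the K\"unneth theorem \cite[Theorem 1.5]{GPS2} gives a fully faithful functor
\[
\Fun([1]^N,\Perf k)\to\Perf\W(\C^N,\Sigma;k).
\]
It takes $E_t$ to a product of linking arcs. This product meets the relative core once and transversely, in the cone over a top simplex. By the proof of \cite[Theorem 1.14]{GPS2} it is isomorphic, up to shift, to the linking disk of that simplex. We obtain a bijection between faces of the cube and critical handles.

The linking disks generate \cite[Theorem 1.13]{GPS2}, so the functor is an equivalence. By stop removal \cite[Theorem 1.20]{GPS2}, deleting the simplices in $T$ is the quotient by their linking disks. Theorem \ref{t:cube} finishes the proof.
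\end{proof}

\subsection{Proof of Theorem \ref{t:pairs}}\label{s:converse}
Lemma \ref{l:lift} and Theorem \ref{t:fermat} give $(1)\Rightarrow(3)$, and $(3)\Rightarrow(2)$ is trivial. For $(2)\Rightarrow(1)$ we use Efimov's finiteness criterion \cite{Ef}. It says that a Morita retract $\A$ of a finite cell category over a field is Morita equivalent to a finite cell category if and only if the class of the diagonal bimodule lies in the image of
\[
K_0(\A^{op})\otimes K_0(\A)\to K_0(\A^{op}\otimes\A).
\]

Let $\hat X$ be the Weinstein manifold obtained by joining two copies of $(X,F)$ with the handle $F\times T^*[0,1]$. By \cite[Theorem 1.28]{GPS2} there is a Morita equivalence
\begin{equation}\label{e:double}
\W(\hat X)\simeq\W(X,F)\sqcup_{\W(F)}\W(X,F),
\end{equation}
so $\W(X,F)$ is a retract of $\W(\hat X)$. By \cite{GP}, $\hat X$ is deformation equivalent to a Lefschetz fibration with Weinstein fiber. Generation by thimbles and stop removal \cite{GPS2} present $\W(\hat X)$ as the quotient of a directed category by finitely many objects. It is therefore finite cell, by Section \ref{s:cell}.

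Finally, the diagonal bimodule of $\W(X,F)$ is a twisted complex of representable bimodules. This follows from \cite[Proposition 1.6]{GPS2} and generation for the product, as in the proof of smoothness given there. So Efimov's criterion applies. \qed

\section{Lagrangian realization}\label{s:lag}
Here we prescribe the Floer algebra of a union of Lagrangian disks in the ball. We first solve the corresponding problem for sheaves.

For objects $X_1,\dots,X_r$ of a DG- or $A_\infty$-category, let $\langle X_1,\dots,X_r\rangle^\to$ be their directed subcategory. We say that the objects \emph{realize} a directed category $A$ if, after shifting them, this subcategory is quasi-isomorphic to $A$. For an open set $U$, let $\Q_U$ be the constant sheaf extended by zero. The cohomology of $\Hom(\Q_U,\Q_{U'})$ is $H^*(U,U\setminus U')$.

\subsection{Open polyhedra}
\begin{prop}\label{p:poly}
Every directed category $A$ over $\Q$ is realized by sheaves $\Q_{U_1},\dots,\Q_{U_r}$, where the $U_i$ are bounded contractible open polyhedra in a Euclidean space.
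\end{prop}
\begin{proof}
We use induction on $r$, the case $r=1$ being clear. Suppose that $U_1,\dots,U_{r-1}$ realize the subcategory $A_{<r}$. Replace $U_i$ by $U_i\times(0,i)$. The complex $\Hom(\Q_{(0,i)},\Q_{(0,j)})$ is $\Q$ for $i\le j$ and zero for $i>j$, so the full subcategory on the new sheaves is now $A_{<r}$, up to shifts.

The module $\Hom_A(-,r)$ over $A_{<r}$ is perfect. It is therefore represented by a twisted complex $\mathcal G$ of the $\Q_{U_i}$. Choose a closed cube $C$ containing the $\bar U_i$ in its interior $C^\circ$, and a triangulation of $C$ compatible with the $U_i$. Then $\mathcal G$ is a diagram on the poset $P$ of simplices.

Apply Lemma \ref{l:complex}(b) to the dual diagram on $P^{op}$. We obtain a $P^{op}$-complex $K$ with
\[
\tilde C^*(K(\sigma);\Q)\simeq\mathcal G_\sigma[-d]
\]
as diagrams in $\sigma\in P$. Embed $K$ linearly in an open box $I$. Define a compact polyhedron
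\[
Z=\bigcup_{\tau\in J(K)}\ell(\tau)\times\tau\subset C\times I,
\]
where simplices are closed and the label $\bot$ stands for $C$. The fiber of $Z$ over an interior point of $\sigma$ is $K(\sigma)$. The part of $Z$ over the open star of $\sigma$ projects to $K(\sigma)$ by a homotopy equivalence, compatibly with inclusions of stars. So for the projection $\pi\colon C^\circ\times I\to C^\circ$ we have
\begin{equation}\label{e:push}
R\pi_*\Q_{(C^\circ\times I)\setminus Z}\simeq\fib(\Q\to R\pi_*\Q_Z)\simeq\mathcal G[-d-1].
\end{equation}

Now put
\[
U_i'=U_i\times I\times(0,1)\quad(i<r),\qquad
U_r'=\bigl(C^\circ\times I\times(0,2)\bigr)\setminus\bigl(Z\times(0,1]\bigr).
\]
The set $U'_r$ is contractible, as one sees by pushing the last coordinate into $(1,2)$. The functor $\mathcal F\mapsto\mathcal F\boxtimes\Q_{I\times(0,1)}$, followed by extension by zero, is fully faithful on sheaves on $C^\circ$. By \eqref{e:push} its right adjoint takes $\Q_{U_r'}$ to $\mathcal G[-d-1]$. Thus $\Q_{U'_r}$ defines the module $\Hom_A(-,r)$ up to shift, and the $\Q_{U_i'}$ realize $A$.
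\end{proof}

\subsection{Star-shaped domains}
For a smooth function $f$ on $S^{n-1}$, let $\mathcal O(f)\subset\R^n$ be the open star-shaped domain with boundary $|x|=e^{f(x/|x|)}$.

\begin{prop}\label{p:star}
Let $A$ be a directed category over $\Q$. There is $n_0$ such that for every $n>n_0$ there are smooth functions $f_1,\dots,f_r$ on $S^{n-1}$ with the following properties.
\begin{enumerate}
\item[(a)] The sheaves $\Q_{\mathcal O(f_i)}$ realize $A$. For $i<j$, the cohomology of $\Hom(\Q_{\mathcal O(f_i)},\Q_{\mathcal O(f_j)})$ lies in degrees $[0,n_0]$.
\item[(b)] For $i<j$ the function $f_j-f_i$ is Morse and has $0$ as a regular value. Its critical points with negative value have index less than $n_0$.
\end{enumerate}
\end{prop}
\begin{proof}
We will use the following observation. Suppose that $u\colon X_j'\to X_j$ induces quasi-isomorphisms on $\Hom(X_i,-)$ for $i<j$ and on $\Hom(-,X_l)$ for $l>j$. Then replacing $X_j$ by $X'_j$ does not change the directed subcategory. To see this, form the directed category containing both objects, with $\Hom(X_j',X_j)=\Q u$. The two subcategories are respectively right and left orthogonal to the cone of $u$. So they embed in the quotient by this cone, with the same image.

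\emph{Step 1.} View the sets $U_i$ of Proposition \ref{p:poly} as subsets of a sphere $S^{n_0-1}$. Let $O_i\subset\R^{n_0}$ be the union of the open unit ball and the set $[1,2)\times U_i$, in polar coordinates. Then $O_i\setminus O_j=[1,2)\times(U_i\setminus U_j)$, and both $O_i$ and $U_i$ are contractible. Hence restriction to the sphere of radius $3/2$ is a quasi-isomorphism on morphism complexes, and the $\Q_{O_i}$ realize $A$.

\emph{Step 2.} We smooth the boundaries as in \cite{NZ}. Choose semialgebraic $C^2$ functions $\mu_i\ge0$ with $\{\mu_i>0\}=U_i$. Let $O_i^\epsilon$ be the star-shaped domain with radius
\[
(1-\epsilon)\Bigl(1+\frac{\mu_i}{\mu_i+\epsilon}\Bigr).
\]
These domains increase to $O_i$ as $\epsilon\to0$. Let $S_i$ be the union of the microsupport of $\Q_{O_i}$ and the limit of the microsupports of the $\Q_{O_i^\epsilon}$. It is a closed semialgebraic conic isotropic set. By the microlocal Bertini--Sard theorem \cite[Section 8.3]{KS}, for small $\epsilon$ the nonzero conormals of $\partial O_j^\epsilon$ avoid every $S_l$.

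Replace $O_j$ by $O_j^{\epsilon_j}$ for $j=1,\dots,r$ in turn, with $\epsilon_j$ small compared to the earlier choices. We check the hypotheses of the observation. For $l>j$, the microlocal Morse lemma \cite[Corollary 5.4.19]{KS} shows that $\Q_{O_l}$ has the same sections over $O_j$ and over $O_j^{\epsilon_j}$.

For $i<j$, the hypersurface $\partial O_i^{\epsilon_i}$ is non-characteristic for $\Q_{O_j}$, and for $\Q_{O_j^\epsilon}$ with $\epsilon\le\epsilon_j$. Sections of these sheaves over $O_i^{\epsilon_i}$ therefore agree with sections over its compact closure. By transversality they do not depend on $\epsilon$, and by compactness their colimit is the complex of sections of $\Q_{O_j}$.

The new boundaries are pairwise transverse. Shrinking each domain by a $C^1$-small amount and using the observation again, we obtain domains $\mathcal O(g_i)$ that realize $A$. Here the $g_i$ are smooth, and their differences are Morse with regular value $0$.

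\emph{Step 3.} Write points of $S^{n-1}$ as $(x,\xi)\in\R^{n_0}\times\R^{n-n_0}$ and put $s=|\xi|^2$. Let $a(s)$ equal $1$ near $0$ and $0$ near $1$. Define
\[
f_i=a(s)\,g_i(x/|x|)+\kappa\, i\,s ,
\]
with $\kappa$ so large that $f_j-f_i$ has positive $s$-derivative for all $i<j$. Then $\{f_j<f_i\}$ deformation retracts to $\{g_j<g_i\}$. So restriction to $\R^{n_0}$ is a quasi-isomorphism of directed subcategories, which proves (a).

The critical set of $f_j-f_i$ consists of the critical points of $g_j-g_i$, with the same values and indices, and the sphere $s=1$, where the value is positive. A small perturbation near this sphere gives (b).
\end{proof}

\subsection{Proof of Theorem \ref{t:lef}}\label{s:lef}
Take $n\ge3$ and functions as in Proposition \ref{p:star}. Let $L_i\subset T^*\R^n$ be the exact Lagrangian obtained by rounding the corner of the union of $\mathcal O(f_i)$ and the outward conormal bundle of its boundary. The boundaries are pairwise transverse, so the Legendrians $\Lambda_i=\partial_\infty L_i$ are disjoint.

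We use the following case of the Nadler--Zaslow correspondence \cite{NZ}; see \cite{GPS3} for arbitrary coefficients. For bounded domains with smooth, pairwise transverse boundaries, the directed Floer category of these Lagrangians is quasi-isomorphic to the directed category of the constant sheaves on the domains. Both sides are invariant under small isotopies, so the boundaries may be assumed analytic. It follows that the $L_i$ realize $A$.

The $L_i$ lie over a large closed ball, whose cotangent bundle is a Liouville sector with convex completion $\C^n$. We may thus regard them as disks in the $2n$-ball. Shrinking $\mathcal O(f_i)$ to a point gives an isotopy from $L_i$ to a cotangent fiber. So each $L_i$ is a standard Lagrangian disk and each $\Lambda_i$ is a standard unknot.

Attach a Weinstein handle along each $\Lambda_i$, using a parametrization that extends over $L_i$. We obtain a Weinstein manifold $X_\Lambda$ with framed exact Lagrangian spheres $V_i$, the unions of the $L_i$ with the cores of the handles. These spheres intersect only in the ball. By the integrated maximum principle \cite[Lemma 7.2]{AS1}, the polygons that define their directed category stay in the ball. Hence the $V_i$ realize $A$. Any ordered collection of framed exact spheres is a basis of vanishing cycles for an exact Lefschetz fibration \cite[Section 16]{Se}. \qed

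\section{Duality and Calabi--Yau completions}\label{s:dual}
We now pass from the Lagrangian invariant prescribed in Section \ref{s:lag} to the Legendrian invariant, and prove Theorem \ref{t:cy}. Put $\kk=\Q^r$ and
\[
B=\bigoplus_{i,j}CF^*(V_i,V_j).
\]
We write $\#$ for the linear dual and $\Omega$ for the cobar construction over $\kk$.

Grade the Reeb chords of $\Lambda=\bigcup\Lambda_i$ as generators of the algebra $LA^*$ of \cite{EL}, so that the chord of the standard unknot has degree $n$. We use \cite[Theorems 2, 4 and 6]{EL} in the following form. Suppose that all chords have degree at least $2$, with finitely many in each degree. Then $H^*(B)$ is the sum of $\kk$ and a part in degrees $\ge2$, and the wrapped Floer algebra of the cocores of $X_\Lambda$ is quasi-isomorphic to
\begin{equation}\label{e:EL}
CE^*(\Lambda)\simeq\mathrm{RHom}_B(\kk,\kk).
\end{equation}

\subsection{The Chekanov--Eliashberg algebra of the link}
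\begin{lem}\label{l:chords}
For large $n$ there are a contact form and gradings of the $L_i$ for which the hypothesis on chords holds. The gradings differ from those of Proposition \ref{p:star}(a) by shifts that do not depend on $n$.
\end{lem}
\begin{proof}
Multiplying all $f_i$ by a small constant is a Legendrian isotopy. It places $\Lambda$ in a standard neighborhood $J^1S^{n-1}$ of the unknot, as the union of the $1$-jets of the $f_i$. Put the unknot in a small Darboux chart of an irrational ellipsoid. Chords that leave the chart have large degree, growing linearly with the action; compare \cite[Section 7.1]{BEE}.

There are two kinds of chords from $\Lambda_i$ to $\Lambda_j$ in the chart. One chord is close to the chord of the unknot and has degree $n$. The others correspond to the critical points of $f_j-f_i$ with positive value, and their degrees are the Morse indices. Shift the gradings so that $2(j-i)$ is added to all these degrees.

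For $i<j$ all degrees are now at least $2$. For $i=j$ the only degree is $n$. For $i>j$, Proposition \ref{p:star}(b) shows that the Morse indices are at least $n-n_0$. So these degrees are at least $n-n_0-2r$.
\end{proof}

Write $A$ for the directed subalgebra of $B$ with these gradings, and put $D=\Omega(A^\#)$, using a minimal model of $A$.

\begin{prop}\label{p:CE}
For large $n$ we have $CE^*(\Lambda)\simeq\Pi_n(D)$.
\end{prop}
\begin{proof}
Replace $B$ by a strictly unital minimal model. Write $B=A\oplus M$, where $M$ consists of the morphisms from $V_i$ to $V_j$ with $i>j$ and the top classes of the spheres. The non-identity part of $A$ lies in degrees $[2,c]$, where $c=n_0+2r$. By Poincar\'e duality, $M$ lies in degrees $[n-c,n]$.

Consider an operation with non-identity inputs $b_l$, of which $e$ lie in $M$. Its output has degree
\[
2+\sum(|b_l|-1)\ge2+e(n-c-1).
\]
Let $n>2c$. If $e\ge2$ this degree exceeds $n$, so the output vanishes. If $e=1$ it exceeds $c$, so the output lies in $M$. If $e=0$ the output lies in $A$ by directedness. Thus $B$ is the trivial extension of $A$ by the bimodule $M$.

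There is a quasi-isomorphism of $A$-bimodules $B\simeq B^\#[-n]$ inducing Poincar\'e duality \cite[Section 5]{Se3}. Restricting it to $M$ and projecting to $A^\#[-n]$ gives $M\simeq A^\#[-n]$.

Since $B$ is finite-dimensional and simply-connected, the right side of \eqref{e:EL} is $\Omega(B^\#)$. The differential of this algebra preserves the number of letters from $M^\#\simeq A[n]$. So it is the tensor algebra over $D$ of the twisted bimodule $D\otimes_\kk A[n-1]\otimes_\kk D$. The diagonal of $D$ has the Koszul resolution $D\otimes_\kk A^\#\otimes_\kk D$, whose bimodule dual is $D\otimes_\kk A\otimes_\kk D$. Hence this twisted bimodule is $D^![n-1]$.
\end{proof}

\subsection{Proof of Theorem \ref{t:cy}}
By Lemma \ref{l:lift} and Theorem \ref{t:cube}, $\Perf\A\simeq\Perf A/\langle E\rangle$, where $A$ is directed and $E$ is a single object, the sum of the $E_t$. Form a directed category with objects $0,1,\dots,r$ by placing $E$ before the objects of $A$. Realize it by disks $L_0,\dots,L_r$ as in Section \ref{s:lef}, but attach handles only along $\Lambda_1,\dots,\Lambda_r$. We obtain a manifold $X_\Lambda$ containing spheres $V_i$ and a disk $L_0$ with Legendrian boundary. Up to shifts,
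\begin{equation}\label{e:ext}
\langle L_0,V_1,\dots,V_r\rangle^\to\simeq\langle E,1,\dots,r\rangle^\to .
\end{equation}
The left side may be computed in $\W(X_\Lambda)$, because the $V_i$ are compact.

The cocores generate $\W(X_\Lambda)$ \cite{CDGG,GPS2}. So Proposition \ref{p:CE} gives $\Perf\W(X_\Lambda)\simeq\Perf\Pi$, where $\Pi=\Pi_n(D)$. The algebra $\Pi$ is free over $\kk$ on generators of negative degree. Each $V_i$ meets one cocore once and misses the others, so it corresponds to the simple module $k_i$.

We next identify the module $Q$ corresponding to $L_0$. The generators of its minimal semifree model are dual to $\bigoplus_iHF^*(L_0,V_i)$. By Proposition \ref{p:star}(a), their degrees lie in an interval whose length does not depend on $n$. The generators of $\Pi$ outside $D$ have degree at most $c+1-n$. For large $n$ they cannot occur in the differential of $Q$. Therefore
\[
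Q\simeq Q'\otimes_D\Pi\quad\text{for some }Q'\in\Perf D .
\]

Restriction to $D$ preserves the complexes $\Hom(k_i,k_j)$ for $i<j$, since it is the projection $B\to A$. By adjunction it identifies the module $\Hom_\Pi(Q,k_\bullet)$ with $\Hom_D(Q',k_\bullet)$. The $k_i$ form a full exceptional collection of $\Perf D$. So \eqref{e:ext} gives an equivalence $\Perf D\simeq\Perf A$ that takes $Q'$ to a shift of $E$. Calabi--Yau completion is Morita invariant and commutes with localization \cite[Section 4]{Ke}. Hence
\[
\Perf\W(X_\Lambda)/\langle L_0\rangle\simeq\Perf\Pi/\langle Q'\otimes_D\Pi\rangle\simeq\Perf\Pi_n(\A).
\]

It remains to realize this quotient. The disk $L_0$ is standard, so it is the cocore in the presentation of the ball as $D^*S^{n-1}\times D^2$ with one critical handle. The spheres $\Lambda_1,\dots,\Lambda_r$ are disjoint from the belt sphere $\Lambda_0$, so their handles can be attached before this one. Thus $X_\Lambda$ is obtained from a Weinstein manifold $X$ by attaching a single handle with cocore $L_0$. By \cite[Proposition 11.2]{GPS2}, restriction to $X$ is the quotient by this cocore. \qed

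\section{Examples and Applications}\label{s:app}
\subsection{Mirrors of projective varieties}
\begin{cor}
Let $Y$ be a smooth projective variety over $\Q$.
\begin{enumerate}
\item There is a Weinstein pair with $\Perf\W(X,F)\simeq\Perf Y$ if and only if $[\mathcal O_\Delta]$ lies in the image of $K_0(Y)\otimes K_0(Y)\to K_0(Y\times Y)$.
\item There is an exact Lefschetz fibration whose Fukaya--Seidel category is Morita equivalent to $\Perf Y$ if and only if $Y$ has a full exceptional collection.
\end{enumerate}
\end{cor}
\begin{proof}
A smooth and proper category is a Morita retract of a finite cell category \cite{TV}. So (1) follows from Theorem \ref{t:pairs} and Efimov's criterion. Part (2) follows from Theorem \ref{t:lef}.
\end{proof}

The condition in (1) holds for every variety with a paving by affine spaces, for example for all split flag varieties $G/P$. It fails for curves of positive genus, since products of classes act trivially on $H^1$.

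\subsection{Phantoms}
\begin{cor}
There is a Weinstein pair for which $\Perf\W(X,F)$ is nonzero, smooth and proper, and has vanishing $K_0$ and Hochschild homology.
\end{cor}
\begin{proof}
Krah \cite{Kr} found an exceptional collection of maximal length that is not full on the blow-up of $\mathbb P^2$ in ten general points. The conditions on the points are Zariski open, so we may take them rational. The quotient by this collection has the stated properties. The surface also has a full exceptional collection, so the quotient is finite cell by Section \ref{s:cell}. Now apply Theorem \ref{t:pairs}.
\end{proof}

\subsection{Proof of Theorem \ref{t:primes}}
Let $R$ be the ring with generators $s,t,x,y,a,b$ and relations
\[
ts=1,\qquad xs=s(x+1),\qquad xe=e,\qquad yx=1,\qquad aeb=1,
\]
where $e=1-st$. For $j\ge0$ we have $xs^je=(j+1)s^je$. Hence
\[
1=at^jyxs^jeb=(j+1)\,at^jys^jeb ,
\]
so $R$ is a $\Q$-algebra.

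It is not zero. Let $W$ be a rational vector space of countably infinite dimension and put $U=\bigoplus_{j\ge0}W$. Let $s$ and $t$ be the two shifts, so that $e$ is the projection to the summand $j=0$. Let $x$ act on the $j$-th summand by $j+1$, and put $y=x^{-1}$. Let $b$ be an isomorphism from $U$ onto $eU$, and let $a$ be a left inverse. This defines a representation of $R$.

Let $\A$ be the finite cell spectral algebra with six generators of degree zero and one cell for each of the five relations. It is connective with $\pi_0\A=R$. So $\A\otimes\Q\ne0$, while $\A\otimes\mathbb F_p=0$ for every $p$. By Theorem \ref{t:fermat} there is a pair $(\C^N,F)$ whose Fukaya category is nonzero over $\Q$ and zero over every $\mathbb F_p$.

Let $X$ be its double. By \eqref{e:double}, over any field $\W(X)$ is generated by two copies of $\W(\C^N,F)$ and retracts onto either of them. So $\W(X)$ vanishes over the same fields. For a Weinstein manifold, symplectic cohomology is the Hochschild cohomology of the wrapped Fukaya category \cite{Ga,CDGG}, and it vanishes exactly when that category does. \qed

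\begin{thebibliography}{99}
\bibitem{AS1} M. Abouzaid and P. Seidel, \emph{An open string analogue of Viterbo functoriality}, Geom. Topol. 14 (2010).
\bibitem{AS2} M. Abouzaid and P. Seidel, \emph{Altering symplectic manifolds by homologous recombination}, preprint (2010).
\bibitem{Ad} J. F. Adams, \emph{On the cobar construction}, Proc. Nat. Acad. Sci. USA 42 (1956).
\bibitem{BEE} F. Bourgeois, T. Ekholm and Y. Eliashberg, \emph{Effect of Legendrian surgery}, Geom. Topol. 16 (2012).
\bibitem{CDGG} B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini and R. Golovko, \emph{Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, arXiv:1712.09126.
\bibitem{Ef} A. I. Efimov, \emph{Wall finiteness obstruction for DG categories}, preprint.
\bibitem{EL} T. Ekholm and Y. Lekili, \emph{Duality between Lagrangian and Legendrian invariants}, Geom. Topol. 27 (2023).
\bibitem{EtL} T. Etg\"u and Y. Lekili, \emph{Koszul duality patterns in Floer theory}, Geom. Topol. 21 (2017).
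\bibitem{FLTZ} B. Fang, C.-C. M. Liu, D. Treumann and E. Zaslow, \emph{A categorification of Morelli's theorem}, Invent. Math. 186 (2011).
\bibitem{FH} D. Favero and J. Huang, \emph{Homotopy path algebras}, preprint (2022).
\bibitem{Ga} S. Ganatra, \emph{Symplectic cohomology and duality for the wrapped Fukaya category}, thesis, MIT (2012).
\bibitem{GPS2} S. Ganatra, J. Pardon and V. Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024), arXiv:1809.03427.
\bibitem{GPS3} S. Ganatra, J. Pardon and V. Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024), arXiv:1809.08807.
\bibitem{GP} E. Giroux and J. Pardon, \emph{Existence of Lefschetz fibrations on Stein and Weinstein domains}, Geom. Topol. 21 (2017).
\bibitem{HKK} F. Haiden, L. Katzarkov and M. Kontsevich, \emph{Flat surfaces and stability structures}, Publ. Math. IH\'ES 126 (2017).
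\bibitem{KL} D. Karabas and S. Lee, \emph{The wrapped Fukaya category of plumbings}, arXiv:2405.10783.
\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer (1990).
\bibitem{Ke} B. Keller, \emph{Deformed Calabi--Yau completions}, J. Reine Angew. Math. 654 (2011).
\bibitem{Ko} M. Kontsevich, \emph{Symplectic geometry of homological algebra}, Arbeitstagung notes (2009).
\bibitem{Kr} J. Krah, \emph{A phantom on a rational surface}, Invent. Math. 235 (2024).
\bibitem{Ku} T. Kuwagaki, \emph{The nonequivariant coherent-constructible correspondence for toric stacks}, Duke Math. J. 169 (2020).
\bibitem{LS} O. Lazarev and Z. Sylvan, \emph{Prime-localized Weinstein subdomains}, Geom. Topol. 27 (2023).
\bibitem{LP} Y. Lekili and A. Polishchuk, \emph{Derived equivalences of gentle algebras via Fukaya categories}, Math. Ann. 376 (2020).
\bibitem{LU} Y. Lekili and K. Ueda, \emph{Homological mirror symmetry for Milnor fibers of simple singularities}, arXiv:2004.07374.
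\bibitem{Li} Y. Li, \emph{Koszul duality via suspending Lefschetz fibrations}, arXiv:1710.09186.
\bibitem{NZ} D. Nadler and E. Zaslow, \emph{Constructible sheaves and the Fukaya category}, J. Amer. Math. Soc. 22 (2009).
\bibitem{Ne} A. Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ec. Norm. Sup\'er. 25 (1992).
\bibitem{NRS} A. Neeman, A. Ranicki and A. Schofield, \emph{Representations of algebras as universal localizations}, Math. Proc. Cambridge Philos. Soc. 136 (2004).
\bibitem{Se} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, EMS (2008).
\bibitem{Se2} P. Seidel, \emph{Suspending Lefschetz fibrations, with an application to local mirror symmetry}, Comm. Math. Phys. 297 (2010).
\bibitem{Se3} P. Seidel, \emph{Fukaya $A_\infty$-structures associated to Lefschetz fibrations. I}, J. Symplectic Geom. 10 (2012).
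\bibitem{TV} B. To\"en and M. Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).
\bibitem{Wa} A. Ward, \emph{A Weinstein manifold without any spherical Fukaya category}, arXiv:2611.24930.
\end{thebibliography}

\end{document}
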